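\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{cor*}{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}
\newtheorem{para}[equation]{}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\la}{\lambda}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\et}{\mathrm{et}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
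\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PSO}{PSO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\HSpin}{HSpin}
\DeclareMathOperator{\CH}{CH}

\begin{document}
\title[Trace forms and unramified cohomology]{Trace forms and unramified cohomology\\ in degree three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize, in terms of root system data, the lattice spanned by the trace forms of a semisimple group. We deduce that the classifying space of every connected complex linear algebraic group has trivial unramified cohomology in degree three, completing work of Saltman, Merkurjev, and Baek. For a general homogeneous space with connected stabilizer, this cohomology is killed by $2$ but need not vanish. As a corollary, the integral Hodge conjecture in degree four holds for smooth projective models of the former spaces and can fail for those of the latter.
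\end{abstract}

\maketitle

Let $H$ be a connected closed subgroup of a connected linear algebraic group $G$ over $\C$. We write $H^d_\nr(G/H)$ for the \emph{unramified cohomology} of $G/H$: the group of classes in the Galois cohomology $H^d(\C(G/H), \Q/\Z)$ that have residue zero at every discrete valuation trivial on $\C$. It is a stable birational invariant. When $G = \SL_n$, the stable birational class of $G/H$ depends only on $H$ and is denoted $BH$. It is also the class of $V/H$ for every generically free representation $V$ of $H$.

The group $H^2_\nr(G/H)$ is always zero. This is due to Bogomolov \cite{Bog} for $G$ simply connected and to Borovoi, Demarche, and Harari \cite{BDH} in general; see also \cite{Bor}. We settle the corresponding question in degree three.

\begin{mainthm} \label{A}
For every connected linear algebraic group $H$ over $\C$, we have $H^3_\nr(BH) = 0$.
\end{mainthm}

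Saltman \cite{Sal} proved this for $\PGL_n$. Merkurjev \cite{M:nr} proved it for almost simple $H$ and showed that there is no odd torsion for any reductive $H$. The $2$-torsion was then shown to vanish when the simple factors of $H$ are all of type $A$ \cite{M:A}; all of type $B$, all of type $C$, or all of type $D$ \cite{B:BCD}; all exceptional \cite{B:exc}; or when $H$ is adjoint \cite{B:adj}. To my knowledge the general case was open. Our proof does not use these results.

For other $G$ the answer is different.

\begin{mainthm} \label{B}
Let $H \subseteq G$ be connected linear algebraic groups over $\C$.
\begin{enumerate}
\item The group $H^3_\nr(G/H)$ is isomorphic to $(\Z/2)^k$ for some $k \ge 0$. \label{B1}
\item Every $k$ occurs. We have $k = 1$ for $G = (\Spin_9)^6 \times \Sp_8$ and a suitable semisimple subgroup $H$ of type $A_1^{11}$. \label{B2}
\end{enumerate}
\end{mainthm}

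On a smooth projective unirational variety, $H^3_\nr$ is isomorphic to the group of integral Hodge classes of degree $4$ modulo the algebraic ones, by Colliot-Th\'el\`ene and Voisin \cite[Th.~1.1]{CTV}. Therefore:

\begin{cor*}
On a smooth projective variety birational to $G/H$, twice every integral Hodge class of degree $4$ is algebraic. The factor $2$ can be omitted if $G = \SL_n$, but not in general.
\end{cor*}

It also follows that the $219$-dimensional space in Theorem \ref{B}\eqref{B2} is not retract rational; compare \cite[Problem 1.1]{CZ}.

\smallskip
Both theorems come from a statement about trace forms. Suppose that $H$ is semisimple, with maximal torus $T$ and Weyl group $W$. Write $Q(H)$ for the lattice of $W$-invariant integer-valued quadratic forms on the cocharacter lattice $T_*$, and $D(H)$ for the sublattice spanned by the trace forms $x \mapsto \frac12 \operatorname{trace}(\mathrm{d}\rho(x)^2)$ of the representations $\rho$ of $H$. For $\sigma \in T_* \otimes \Q$, put
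\[
W_\sigma := \{ w \in W \mid w\sigma - \sigma \in T_* \}.
\]
Following \cite{Bon}, we call $\sigma$ \emph{quasi-isolated} if $W_\sigma$ fixes no nonzero vector of $T_* \otimes \Q$.

\begin{mainthm} \label{C}
Let $H$ be semisimple. A form $q \in Q(H)$, with polar bilinear form $b_q$, belongs to $D(H)$ if and only if $b_q(\sigma, T_*) \subseteq \Z$ for every quasi-isolated $\sigma$.
\end{mainthm}

The idea of measuring trace forms against the integral invariant forms, one Weyl orbit at a time, is taken from Garibaldi \cite{Ga}, who builds on Dynkin and on \cite[Part II]{GMS}. He showed for almost simple $H$ that the primes dividing the index of $D(H)$ in $Q(H)$ are the characteristics in which all quadratic trace forms vanish \cite[\S\S4, 9]{Ga}. The same quotient describes the cohomological invariants of degree three, by Rost and Merkurjev \cite{GMS, M:inv}. The link to ramification is Proposition \ref{test}, which shows that the denominators of $b_q(\sigma, -)$ prevent a class from being unramified.

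\subsection*{Notation}
Groups and varieties are over $\C$, and we ignore Tate twists. For $H$ semisimple, we put $\fa := T_* \otimes \Q$ and write $T^* \subset \fa^*$ for the character lattice. We write
\[
H = \Bigl( \prod\nolimits_i S_i \Bigr) / C
\]
with each $S_i$ almost simple and simply connected and $C$ central. The projection of $C$ to $S_i$ is $C_i$, and $H_i := S_i/C_i$; it is a quotient of $H$. The weight lattice modulo $T^*$ is identified with the character group $C^*$, written additively. Fundamental weights $\omega_j$ are numbered as in \cite{Bou}, and $v_p$ is the $p$-adic valuation.

\section{The lattice $D(H)$ and the Dynkin index}

\begin{para}
Let $q_i$ be the invariant quadratic form for $S_i$ that takes the value $1$ on short coroots. Each $q \in Q(H)$ is $\sum d_i q_i$ for unique integers $d_i$. For $\la \in T^*$, put
\[
t_\la := \frac12 \sum_{\mu \in W\la} \mu^2 .
\]
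This form is integer-valued because $\sum \mu = 0$. The trace form of a representation is the analogous sum over its weights. Characters of representations and orbit sums span the same subgroup of $\Z[T^*]$, so \emph{the $t_\la$ span $D(H)$}.

If $H$ is almost simple, then $t_\la = N(W\la)\, q_1$ for an integer $N(W\la)$, and $D(H)$ is generated by $N(H)\, q_1$, where $N(H)$ is the gcd of these integers. These are the Dynkin indices of \cite[\S1]{Ga}. In general, write $\la = \sum \la_i$ and $W = \prod W_i$. The cross terms in $t_\la$ cancel, leaving
\begin{equation} \label{product}
t_\la = \sum_i \Bigl( N(W_i \la_i) \prod_{j \ne i} |W_j \la_j| \Bigr) q_i .
\end{equation}
In particular $N(H_i)\, q_i$ lies in $D(H)$, and $Q(H)/D(H)$ is finite.
\end{para}

\begin{eg} \label{binom}
For $\SL_n$ and $0 < k < n$, we have
\[
|W\omega_k| = \frac{n}{k} \binom{n-1}{k-1} \quad \text{and} \quad N(W\omega_k) = \binom{n-2}{k-1} = \frac{n-k}{n-1} \binom{n-1}{k-1}.
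\]
Suppose that $k$ is a power of a prime $p$ and $pk$ divides $n$. Then $\binom{n-1}{k-1}$ is prime to $p$, so these two numbers have valuations $v_p(n/k)$ and $v_p(k)$ respectively.
\end{eg}

\section{Quasi-isolated points}

For $\sigma \in \fa$, define a homomorphism
\[
\phi_\sigma \colon Q(H) \to \fa^*/T^*, \qquad q \mapsto b_q(\sigma, -).
\]
Theorem \ref{C} says that $D(H)$ is the common kernel of the $\phi_\sigma$ with $\sigma$ quasi-isolated. One inclusion is easy.

\begin{lem} \label{easy}
If $\sigma$ is quasi-isolated, then $\phi_\sigma$ vanishes on $D(H)$.
\end{lem}

\begin{proof}
We have $\phi_\sigma(t_\la) = \sum_{\mu \in W\la} \mu(\sigma)\, \mu$. On each $W_\sigma$-orbit in $W\la$, the coefficient $\mu(\sigma)$ is constant modulo $\Z$. The sum of such an orbit is fixed by $W_\sigma$, so it is zero.
\end{proof}

\begin{para}
Let $S$ be almost simple and simply connected of rank $\ell$, and let $b$ be the polar form of its normalized quadratic form. Write the highest root and its coroot as $\sum n_j \alpha_j$ and $\sum n_j^\vee \alpha_j^\vee$, and put $n_0^\vee := 1$ and $\omega_0 := 0$. The vertices of the fundamental alcove are $a_0 = 0$ and $a_j = \omega_j^\vee / n_j$ for $1 \le j \le \ell$. Since $b(\alpha_j^\vee, -) = (n_j / n_j^\vee)\, \alpha_j$, we have $b(a_j, -) = \omega_j / n_j^\vee$ for $0 \le j \le \ell$.

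An element $z$ of the center of $S$ acts on the alcove by an affine map $a \mapsto w_z a + y_z$, where $w_z$ is in the Weyl group and $y_z$ is a coweight representing $z$ \cite[VI.2.3]{Bou}. This action permutes the vertices by automorphisms of the extended Dynkin diagram, so it preserves the $n_j^\vee$. Let $O \subseteq \{0, \dots, \ell\}$ be an orbit of a subgroup of the center. Write $\sigma_O$ for the barycenter of $\{a_j \mid j \in O\}$. Then
\begin{equation} \label{bary}
b(\sigma_O, -) = \frac{1}{m_O} \sum_{j \in O} \omega_j, \qquad \text{where } m_O := \sum_{j \in O} n_j^\vee .
\end{equation}
In particular, \emph{if $d$ is an integer and $d\, b(\sigma_O, -)$ is a weight, then $m_O$ divides $d$.} (For $O = \{0\}$ we have $m_O = 1$.)
\end{para}

These barycenters appear in Bonnaf\'e's classification of quasi-isolated elements \cite{Bon}, and the numbers $m_O$ appear in \cite{BFM}. We need only the following.

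\begin{lem} \label{points}
Let $H$ be semisimple and let $C'$ be a subgroup of $C$. For each $i$, let $O_i$ be an orbit of the projection of $C'$ to $S_i$. Then $\sigma := (\sigma_{O_i})_i$ is quasi-isolated.
\end{lem}

\begin{proof}
The point $\sigma$ is fixed by the reflections in those walls of the alcove that contain it, and by the affine action of $C'$. All these maps have translation part in $T_*$, so their linear parts belong to $W_\sigma$. Hence, if $a \in \fa$ is fixed by $W_\sigma$, they all fix $\sigma + a$. The $i$-th component of $\sigma + a$ then lies in the affine span of the vertices in $O_i$, and its barycentric coordinates there are all equal. So $a = 0$.
\end{proof}

\section{The numbers $N(H)$ and $m(H)$ for almost simple $H$}

In this section $H = S/C$ is almost simple.

\begin{defn}
Let $m(H)$ be the least common multiple of the $m_O$, as $O$ runs over the orbits of $C$. It is read off from the extended Dynkin diagram and is listed in Table \ref{tab}. We call $H$ \emph{quaternionic} if it is
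\[
\text{$\SL_n/\mu_r$ with $r$ even and $n/r$ odd, \quad or \quad $\PSp_{2n}$ or $\PSO_{2n}$ with $n$ odd.}
\]
In that case $C$ is cyclic of even order $m(H)$, and we write $\theta$ for its unique character of order $2$. The $C$-orbit $O$ of the node $0$ has $m_O = m(H)$.
\end{defn}

\begin{table}[ht]
\begin{tabular}{l|c|l|l}
$H$ & $m(H)$ & some $\la \in T^*$ & $N(W\la)$ \\ \hline\hline
$\SL_n/\mu_r$ & $r$ & a root, $r\omega_1$ & $2n$, $r^2$ \\
$\Sp_{2n}$ ($n \ge 2$) & $1$ & $\omega_1$ & $1$ \\
$\PSp_{2n}$ ($n \ge 2$) & $2$ & a short root, $2\omega_1$ & $2(n-1)$, $4$ \\
$\Spin_n$, $\SO_n$ ($n \ge 7$) & $2$ & $\omega_1$ & $2$ \\
$\PSO_{2n}$ ($n \ge 4$) & $4$ & a root, $2\omega_1$ & $4(n-1)$, $8$ \\
$\HSpin_{2n}$ ($n \ge 6$ even) & $4$ & a root, $2\omega_1$ & $4(n-1)$, $8$ \\
$G_2$ & $2$ & a short root & $2$ \\
$F_4$ & $6$ & a short root & $6$ \\
$E_6$ (either form) & $6$ & a root, $3\omega_1$ & $24$, $54$ \\
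$E_7$ (either form) & $12$ & a root, $2\omega_7$ & $36$, $48$ \\
$E_8$ & $60$ & a root & $60$
\end{tabular}
\medskip
\caption{The number $m(H)$ and some multiples of $N(H)$. For the orbits of roots, see \cite[\S1]{Ga}.} \label{tab}
\end{table}

\begin{prop} \label{simple}
If $H$ is quaternionic, then $N(H)$ divides $2m(H)$. Otherwise, $N(H)$ divides $m(H)$.
\end{prop}

\begin{proof}
Outside type $A$, take the gcd of the entries in the last column of Table \ref{tab}. For $H = \SL_n/\mu_r$, we compare valuations at each prime $p$. If $v_p(r)$ is $0$ or $v_p(n)$, the table again suffices. Otherwise put $k := p^{v_p(r)}$. The weight $\la = (r/k)\, \omega_k$ is in $T^*$, and $v_p(N(W\la)) = v_p(r)$ by Example \ref{binom}.
\end{proof}

\begin{lem} \label{quat}
Suppose that $H$ is quaternionic, and put $m := m(H)$.
\begin{enumerate}
\item There is a weight $\la$ that restricts to $\theta$ on $C$ and satisfies $v_2(|W\la|) = 1$ and $v_2(N(W\la)) = v_2(m) - 1$. \label{quat1}
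\item Let $O$ and $O'$ be the orbits of the node $0$ under $C$ and $\ker\theta$. Then $m\, b(\sigma_O, -)$ and $m\, b(\sigma_{O'}, -)$ are weights, and their restrictions to $C$ are $\theta$ and $0$ respectively. \label{quat2}
\end{enumerate}
\end{lem}

\begin{proof}
\eqref{quat1}: For $\PSp_{2n}$ and $\PSO_{2n}$, take $\omega_1$, whose orbit has $2n$ elements. For $\SL_n/\mu_r$, take $(r/2k)\, \omega_k$ with $k = 2^{v_2(r) - 1}$ and apply Example \ref{binom}.

\eqref{quat2}: By \eqref{bary}, the two linear forms are $\sum_{j \in O} \omega_j$ and $2 \sum_{j \in O'} \omega_j$. For $\PSp_{2n}$ they are $\omega_n$ and $0$. For $\PSO_{2n}$ they are $\omega_1 + \omega_{n-1} + \omega_n$ and $2\omega_1$. The claim holds in both cases because $n$ is odd. For $\SL_n/\mu_r$, put $u := n/r$. The orbits consist of the multiples of $u$ and of $2u$ in $\Z/n$, and $\omega_j$ restricts to $j \in \Z/r = C^*$. So the restrictions are $u r (r-1)/2 \equiv r/2$ and $u r (r/2 - 1) \equiv 0$.
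\end{proof}

\section{Conclusion of proof of Theorem \ref{C}}

Let $H$ be semisimple again, and put $m_i := m(H_i)$. If $H_i$ is quaternionic, we write $\theta_i \in C^*$ for the pullback of its character $\theta$ along $C \to C_i$.

\begin{defn}
A set $I$ of indices is a \emph{relation} if $H_i$ is quaternionic for all $i \in I$, the characters $\theta_i$ for $i \in I$ are distinct, and their sum is zero. We put $q_I := \sum_{i \in I} m_i q_i$. By Proposition \ref{simple}, \emph{$2 q_I$ belongs to $D(H)$.}
\end{defn}

\begin{lem} \label{one}
For each prime $p$ there is a quasi-isolated point $\sigma(p)$ with the following property. If $q \in Q(H)$ and $\phi_{\sigma(p)}(q) = 0$, then
\[
c\, q \equiv q_I \pmod{D(H)}
\]
for some integer $c$ prime to $p$ and some relation $I$.
\end{lem}

\begin{proof}
For each $i$, choose a $C_i$-orbit $O_i$ with $v_p(m_{O_i}) = v_p(m_i)$, taking the orbit of $0$ when $H_i$ is quaternionic. Let $\sigma(p)$ be the point given by Lemma \ref{points} with $C' = C$.

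If $\phi_{\sigma(p)}$ kills $q = \sum d_i q_i$, then $m_{O_i}$ divides $d_i$ for all $i$, by \eqref{bary}. So there is a $c$ prime to $p$ such that $m_i$ divides $c d_i$ for all $i$. By Proposition \ref{simple}, $cq$ is congruent modulo $D(H)$ to $\sum_{i \in I} m_i q_i$ for a set $I$ of quaternionic indices.

Suppose that $\theta_i = \theta_j$ for distinct $i, j \in I$. Let $\la_i, \la_j$ be the weights from Lemma \ref{quat}\eqref{quat1}; their sum is in $T^*$. By \eqref{product}, an odd multiple of $t_{\la_i + \la_j}$ equals $u\, m_i q_i + u' m_j q_j$ with $u, u'$ odd. As $2m_i q_i$ and $2m_j q_j$ are in $D(H)$, so is $m_i q_i + m_j q_j$, and we may delete $i$ and $j$ from $I$. Thus we can arrange that the $\theta_i$ for $i \in I$ are distinct. Finally, Lemmas \ref{easy} and \ref{quat}\eqref{quat2} give $0 = \phi_{\sigma(p)}(cq) = \sum_{i \in I} \theta_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
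By Lemma \ref{easy}, it remains to show that a form $q$ killed by $\phi_\sigma$ for all quasi-isolated $\sigma$ lies in $D(H)$. Fix a prime $p$ and take $c$ and $I$ as in Lemma \ref{one}. Then $q_I$ is also killed by all these $\phi_\sigma$.

Suppose that $I$ has an element $i$, and put $C' := \ker \theta_i$. For $j \in I$, the projection of $C'$ to the cyclic group $C_j$ has index at most $2$. The index is $2$ exactly when $\theta_j$ vanishes on $C'$, that is, when $j = i$. Let $\sigma$ be the point given by Lemma \ref{points} for $C'$ and the orbits of the nodes $0$. By Lemma \ref{quat}\eqref{quat2},
\[
\phi_\sigma(q_I) = \sum_{j \in I \setminus \{i\}} \theta_j = \theta_i \ne 0,
\]
a contradiction. So $I$ is empty, and the order of $q$ in $Q(H)/D(H)$ is prime to $p$. This holds for every $p$, so $q$ is in $D(H)$.
\end{proof}

\section{The cohomology of $G/H$}

\begin{para} \label{reduce}
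\emph{Every $G/H$ with $G$ and $H$ connected is stably birational to one where both are semisimple and $G$ is simply connected. If $G = \SL_n$, then $G$ need not be changed.}

Indeed, let $H'$ be a Levi subgroup of $H$ and $H''$ its derived group. The generic fibers of $G/H'' \to G/H'$ and $G/H' \to G/H$ are torsors under a split torus and a unipotent group, so they are rational. We may therefore replace $H$ by $H''$. Next, a variety is stably birational to its rational quotient by a connected solvable group (Rosenlicht; see \cite[Lemma 2.6]{CZ}). So $G/H$ is stably birational to the rational quotient by $H$ of the flag variety of $G$. That quotient is unchanged if we replace $G$ by the simply connected cover of its largest semisimple quotient, and $H$ by the connected subgroup with the same image in the adjoint group.

\emph{From now on, $G$ is semisimple and simply connected, $H$ is semisimple, and $Y := G/H$.}
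\end{para}

\begin{para} \label{facts}
For a smooth connected quasi-projective variety $X$, write $\cA(X)$ for the group of classes in $H^3(\C(X), \Q/\Z)$ with residue zero along every prime divisor of $X$. It is contravariant for all morphisms, it satisfies $\cA(\mathbb{A}^1 \times X) = \cA(X)$, and it equals $H^3_\nr(X)$ when $X$ is projective \cite[\S4.1]{CT}. Kahn's theorem \cite[Th.~1.1]{K1}, \cite[\S2]{K2} provides a natural exact sequence
\begin{equation} \label{kahn}
0 \to \CH^2(X) \to H^4_\et(X, \Z(2)) \to \cA(X) \to 0 .
\end{equation}
The cycle class map on $\CH^2(X)$ extends to a natural map
\[
\mathrm{cl} \colon H^4_\et(X, \Z(2)) \to H^4(X(\C), \Z),
\]
see \cite{RS}. It is induced by a map of complexes that is a quasi-isomorphism with finite coefficients. The cone has uniquely divisible cohomology, so \emph{$\mathrm{cl}$ has divisible kernel and torsion-free cokernel.}
\end{para}

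For $G = \SL_n$, the next proposition amounts to Merkurjev's description of the invariants of degree three \cite[Th.~3.9]{M:inv}. We give a proof because we need its relation with singular cohomology.

\begin{prop} \label{ident}
We have $H^4(Y(\C), \Z) = Q(H)/Q(G)|_H$, and $\mathrm{cl}$ is surjective for $Y$. Lifting along $\mathrm{cl}$ and applying \eqref{kahn} defines an isomorphism
\[
\frac{Q(H)}{D(H) + Q(G)|_H} \xrightarrow{\ \sim\ } \cA(Y), \qquad q \mapsto [q],
\]
which is natural in the pair $(G, H)$.
\end{prop}

\begin{proof}
The fourth integral cohomology group of the topological classifying space of $H$ is $Q(H)$ \cite[Th.~6]{He}, and the second Chern class of a representation is minus its trace form. Up to homotopy, $Y$ fibers over this simply connected space with fiber $G$. The space $G$ is $2$-connected, $H^4(G, \Z)$ is zero, and transgression identifies $H^3(G, \Z)$ with $Q(G)$. The Serre spectral sequence gives the first claim. The image of $\mathrm{cl}$ contains the image of $D(H)$, which has finite index, so $\mathrm{cl}$ is surjective by \ref{facts}.

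Next, $\cA(Y)$ has finite exponent. Indeed, a class $\alpha \in \cA(Y)$ can be evaluated at points of $Y$ over any field $K \supseteq \C$. The group $G(K)$ is generated by root subgroups, so homotopy invariance shows that $\alpha$ vanishes on the $G(K)$-orbit of the base point. The generic point of $Y$ lies in that orbit for some finite extension $K$ of $\C(Y)$, and then $[K : \C(Y)]$ kills $\alpha$.

The divisible group $\ker(\mathrm{cl})$ therefore maps to zero in $\cA(Y)$, and \eqref{kahn} identifies $\cA(Y)$ with $H^4(Y(\C), \Z)/\mathrm{cl}(\CH^2(Y))$. As on any smooth variety, every class in $\CH^2(Y)$ is the second Chern class of an element of $K_0(Y)$. Because $G$ is simply connected, $K_0(Y)$ is generated by $G$-equivariant bundles \cite{M:K}, that is, by representations of $H$. These have $c_1 = 0$, so $\mathrm{cl}(\CH^2(Y))$ is the image of $D(H)$.
\end{proof}

\begin{eg} \label{arason}
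A homomorphism $H \to \Spin_9$ attaches to the torsor $G \to Y$ a $9$-dimensional quadratic form $\psi$ over $\C(Y)$, with $\psi \perp \langle 1 \rangle$ in $I^3$. \emph{If $q$ is the pullback of the generator of $Q(\Spin_9)$, then $[q]$ is the Arason invariant $e_3(\psi \perp \langle 1 \rangle)$.}

Suppose first that $Y = \SL_{16}/\Spin_9$, with the identity homomorphism. Then $\cA(Y)$ is generated by $[q]$ and has order at most $2$. The Arason invariant lies in $\cA(Y)$, and it is nonzero because the torsor is versal \cite[Part I, 11.7 and 12.3]{GMS}. So the two classes agree. In general, $(G \times \SL_{16})/H$ maps to both $\SL_{16}/\Spin_9$ and $Y$. Its function field is purely transcendental over $\C(Y)$, so the claim follows by naturality.
\end{eg}

\section{A test for ramification}

\begin{prop} \label{test}
Let $q \in Q(H)$ be such that $[q]$ lies in $H^3_\nr(Y)$. Then, for every quasi-isolated $\sigma$, there is a $g \in Q(G)$ with $\phi_\sigma(q) = \phi_\sigma(g|_H)$.
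\end{prop}

We look for ramification along the centralizer of an element of finite order, as Bogomolov and Peyre do for finite groups (see \cite{Pe}). Gille \cite{Gi} computes residues of the Rost invariant in a related way.

\begin{para}
Write $\ee(a) := \exp(2\pi i a) \in T$ for $a \in T_* \otimes \R$, and put $s := \ee(\sigma)$. The centralizer $L$ of $s$ in $G$ is connected, because $G$ is simply connected \cite{St}. It contains the preimage $\Gamma$ of $W_\sigma$ in the normalizer of $T$ in $H$. Put
\[
M := L/\Gamma, \qquad \Mt := L/T, \qquad \Lambda := \pi_2(\Mt) = \ker\bigl(T_* \to \pi_1(L)\bigr).
\]
The map $\Mt \to M$ is a Galois covering with group $W_\sigma$. Since $L$ is connected, the deck transformation $lT \mapsto l\gamma T$ is homotopic to conjugation by $\gamma^{-1}$. So deck transformations act on the image of $\Lambda$ in $H_2(\Mt, \Z)$ through the usual action of $W_\sigma$ on $T_*$. As $\sigma$ is quasi-isolated, we have
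\begin{equation} \label{norm}
\sum_{w \in W_\sigma} w a = 0 \quad \text{for all $a \in \fa$.}
\end{equation}

Choose $n > 0$ such that $\nu := n\sigma$ is a cocharacter of $T$. The formula
\[
f(t^n, l\Gamma) := \nu(t)\, l H
\]
defines a morphism $f \colon \Gm \times M \to Y$. Indeed, $\nu$ sends the $n$-th roots of unity to powers of $s$, which commute with $l$ and lie in $H$.
\end{para}

In the next two lemmas, $q$ is as in Proposition \ref{test}.

\begin{lem} \label{const}
The class $f^* q \in H^4(\C^\times \times M(\C), \Z)$ is pulled back from $M$.
\end{lem}

\begin{proof}
The class $[q]$ comes from $\cA(\overline{Y})$, for a smooth projective compactification $\overline{Y}$ of $Y$. As a map to $\overline{Y}$, $f$ extends over the generic point of $\{0\} \times M$. Hence $f^*[q]$ lies in $\cA(\mathbb{A}^1 \times M) = \cA(M)$. Let $\tilde q \in H^4_\et(Y, \Z(2))$ be a lift of $q$. By \eqref{kahn}, $f^* \tilde q$ differs from a class pulled back from $M$ by an element of $\CH^2(\Gm \times M)$. That element is also pulled back from $M$, by localization and homotopy invariance. Now apply $\mathrm{cl}$.
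\end{proof}

\begin{lem} \label{integral}
The number $b_q(\sigma, x)$ is an integer for every $x \in \Lambda$.
\end{lem}

\begin{proof}
Identify the unit circle $S^1 \subset \C^\times$ with $\R/\Z$. Form a complex $\Sigma$ by attaching to $S^1$ one disc $\Delta_w$ for each $w \in W_\sigma$, along the identity map of the boundary. Over $S^1$, consider the $T$-bundle
\[
\cP := (\R \times T) \big/ \bigl( (\tau + 1, t) \sim (\tau, st) \bigr).
\]
For each $w \in W_\sigma$ it has the section $\tau \mapsto (\tau, \ee(-\tau\, w\sigma))$, and we use this section to extend $\cP$ over $\Delta_w$. The class of $\cP$ on the $2$-cycle $\Delta_w - \Delta_1$ is then $\pm(w\sigma - \sigma) \in T_*$, with a sign independent of $w$. The action of $W_\sigma$ on $T$ fixes $s$. It therefore induces an action on $\cP$, covering the action on $\Sigma$ that fixes $S^1$ and permutes the discs by left translation.

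Let $\cE$ be the quotient of $\cP \times L$ by the relation $(yt, l) \sim (y, lt)$ for $t \in T$. As a $T$-bundle on $\Sigma \times \Mt$, it is the product of $\cP$ and $L \to \Mt$. An element $\gamma \in \Gamma$ with image $w$ acts on $\cE$ by $(y, l) \mapsto (w^{-1} y, l\gamma)$. This makes $\cE$ a principal $\Gamma$-bundle on
\[
\Omega := (\Sigma \times \Mt)/W_\sigma .
\]
The induced $H$-bundle has a characteristic class $q(\cE) \in H^4(\Omega, \Z)$. Over the subspace $S^1 \times M$, the formula $((\tau, t), l) \mapsto \ee(\tau\sigma)\, l t$ gives a $\Gamma$-equivariant map $\cE \to G$ covering $f$. So $q(\cE)$ restricts to $f^* q$ there. By Lemma \ref{const}, we can write
\[
q(\cE) = \xi + \eta,
\]
where $\xi$ is pulled back along $\Omega \to M$ and $\eta$ comes from $H^4(\Omega, S^1 \times M; \Z)$.

View $x$ as a $2$-cycle in $\Mt$, and let $\zeta \in H_4(\Omega, \Z)$ be the image of $\sum_w (\Delta_w - \Delta_1) \times x$. We evaluate $q(\cE)$ on $\zeta$ in two ways. A $T$-bundle on $S^2 \times S^2$ with classes $x'$ and $x$ on the two factors has $q$-characteristic number $b_q(x', x)$. Hence, by \eqref{norm},
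\[
\langle q(\cE), \zeta \rangle = \pm \sum_w b_q(w\sigma - \sigma, x) = \mp |W_\sigma|\, b_q(\sigma, x).
\]
On the other hand, $\zeta$ maps to zero in $H_4(M, \Z)$, so $\langle \xi, \zeta \rangle = 0$. The space $\Omega$ is obtained from $S^1 \times M$ by attaching $\Delta_1 \times \Mt$, so $H_4(\Omega, S^1 \times M; \Z) = H_2(\Mt, \Z)$. The image of $\zeta$ in this group is $\sum_w (w^{-1} x - x) = -|W_\sigma|\, x$. Therefore $\langle \eta, \zeta \rangle$ is divisible by $|W_\sigma|$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{test}]
We claim that $\Lambda$ contains every $x \in T_*$ such that $b_g(\sigma, x) \in \Z$ for all $g \in Q(G)$. Granting this, Lemma \ref{integral} says that $\phi_\sigma(q) \in \operatorname{Hom}(T_*, \Q/\Z)$ vanishes on the annihilator of the finite group $\phi_\sigma(Q(G)|_H)$. By duality it belongs to that group, as desired.

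To prove the claim, embed $T$ in a maximal torus of $G$. Then $\pi_1(L)$ is the coroot lattice of $G$ modulo that of $L$. The group $\Gamma$ acts trivially on $\pi_1(L)$, so the image of $x$ is torsion by \eqref{norm}. That is, $x$ is a rational combination of coroots of $L$, and we must show that it is an integral one. This can be checked in each simple factor of $G$ separately. Fix one, and let $b$ be its normalized form.

Moving $\sigma$ by the affine Weyl group, and $x$ by the linear part, we may assume that $\sigma$ is in the closed fundamental alcove. Let $\alpha_0$ be minus the highest root. The roots $\alpha_j$ whose walls contain $\sigma$ form a base for the root system of $L$. Write $x = \sum x_j \alpha_j^\vee$ in terms of them, with $x_0 := 0$ if $\alpha_0$ is not among them. For these roots, $b(\sigma, \alpha_j^\vee)$ is $0$ if $j \ne 0$ and $-1$ if $j = 0$. Thus $x_0 = -b(\sigma, x)$ is an integer. Then $x - x_0 \alpha_0^\vee$ is in the coroot lattice of $G$, so the other $x_j$ are integers too.
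\end{proof}

\section{Proofs of Theorems \ref{A} and \ref{B}\eqref{B1}}

By \ref{reduce}, we may keep our assumptions on $G$ and $H$. Proposition \ref{ident} shows that $H^3_\nr(Y)$ is finite and that each of its elements is $[q]$ for some $q \in Q(H)$.

\begin{proof}[Proof of Theorem \ref{A}]
Here $G = \SL_n$, and $Q(G)$ is generated by the trace form of the natural representation. So $Q(G)|_H$ lies in $D(H)$. If $[q]$ is unramified, then $\phi_\sigma(q) = 0$ for every quasi-isolated $\sigma$, by Proposition \ref{test} and Lemma \ref{easy}. Theorem \ref{C} gives $q \in D(H)$, so $[q] = 0$.
\end{proof}

Theorem \ref{B}\eqref{B1} follows from a more precise statement.

\begin{prop} \label{shape}
Every class in $H^3_\nr(Y)$ is killed by $2$ and equals $[q_I]$ for some relation $I$.
\end{prop}

\begin{proof}
Let $\alpha$ be such a class and let $p$ be a prime. By Proposition \ref{test}, we can write $\alpha = [q]$ with $\phi_{\sigma(p)}(q) = 0$. Lemma \ref{one} gives $c\alpha = [q_I]$ with $c$ prime to $p$, and so $2c\alpha = 0$. As $p$ is arbitrary, $2\alpha = 0$. Taking $p = 2$ now gives $\alpha = [q_I]$.
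\end{proof}

\begin{eg}
A nonempty relation has at least three elements. So $H^3_\nr(G/H)$ is zero, for every $G$, when $H$ has at most two simple factors.
\end{eg}

\section{Proof of Theorem \ref{B}\eqref{B2}}

We make one class unramified by killing others, in the manner of Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. The classes are Arason invariants of sums of norm forms of quaternion algebras; such invariants are studied in \cite{QT, B:SB, CGV}.

\begin{para} \label{config}
Let $V = \F_2^4$. We view its nonzero vectors as the points of a projective space, so a line has three points and a plane has seven. Fix two planes $\Pi$, $\Pi'$ meeting in a line $\ell_0$, and two distinct points $o, o'$ of $\ell_0$. The set $X := \Pi \cup \Pi'$ has $11$ points. Its subsets with sum zero form an $\F_2$-vector space $R$ of dimension $7$, under symmetric difference.

The elements of $R$ contained in $\Pi$ form a subspace of dimension $4$. Those that also miss $o$ form a subspace of dimension $3$, which has as a basis any three $\ell_1, \ell_2, \ell_3$ of the four lines of $\Pi$ missing $o$. Choose $\ell_4, \ell_5, \ell_6$ in the same way for $\Pi'$ and $o'$. The two $4$-dimensional subspaces meet in $\{\emptyset, \ell_0\}$, so \emph{$\ell_0, \dots, \ell_6$ is a basis of $R$.}
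\end{para}

\begin{para}
Each line $\ell \subset X$ gives a homomorphism $(\SL_2)^X \to (\Spin_3)^\ell \to \Spin_9$. The line $\ell_0$ also gives a homomorphism to $\Sp_8$, by the tensor product of the three natural representations. Each of these sends a central element $(z_x)$ to the product of the signs $z_x$ along the line. Using $\ell_1, \dots, \ell_6$ for the spin groups and $\ell_0$ for $\Sp_8$, we obtain
\[
(\SL_2)^X \to G := (\Spin_9)^6 \times \Sp_8 .
\]
Let $H$ be the image. Every point of $X$ is on one of the seven lines, so the kernel $C$ is central. It is the annihilator of $R$. Thus $C^* = V$, every $H_x$ is $\PGL_2$, and $\theta_x = x$. The relations are the elements $I$ of $R$, and $q_I = 2 \sum_{x \in I} q_x$.
\end{para}

\begin{lem} \label{nonzero}
The map $I \mapsto [q_I]$ is a homomorphism $R \to \cA(Y)$ whose kernel is spanned by $\ell_1, \dots, \ell_6$.
\end{lem}

\begin{proof}
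Let $\la = (\la_x) \in T^* \subset \Z^X$ have $k$ nonzero coordinates. By \eqref{product}, $t_\la = 2^{k-1} \sum \la_x^2 q_x$. The positions of the odd coordinates form an element of $R$, so all coordinates are even if $k \le 2$. Hence all coefficients of $t_\la$ are divisible by $4$. The roots give the forms $4q_x$, so $D(H) = \bigoplus 4\Z\, q_x$.

The vector representation of $\Spin_9$ has Dynkin index $2$, and its pullback along a line $\ell$ has trace form $2q_\ell$. So the generator of $Q(\Spin_9)$ pulls back to $q_\ell$. The generator of $Q(\Sp_8)$ is a trace form. It follows that $I \mapsto q_I$ embeds $R$ in $Q(H)/D(H)$, and that the image of $Q(G)$ there is spanned by $q_{\ell_1}, \dots, q_{\ell_6}$. Now apply Proposition \ref{ident}.
\end{proof}

Put $\epsilon := [q_{\ell_0}]$. It is nonzero by the lemma, and $H^3_\nr(Y) \subseteq \{0, \epsilon\}$ by Proposition \ref{shape}. For a line $\ell \subset \Pi$, the lemma and \ref{config} give
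\begin{equation} \label{values}
[q_\ell] = \begin{cases} \epsilon & \text{if $o \in \ell$,} \\ 0 & \text{otherwise.} \end{cases}
\end{equation}
The same holds for $\Pi'$ and $o'$. It remains to show that $\epsilon$ is unramified.

\begin{para}
Put $K := \C(Y)$. We use coefficients $\Z/2$, noting that $H^3(K, \Z/2)$ injects into $H^3(K, \Q/\Z)$ by the Merkurjev--Suslin theorem. The torsor $G \to Y$ has a boundary in $H^2(K, C)$. This is a linear map $\beta \colon V \to H^2(K, \Z/2)$, and $\beta(x)$ is the class of a quaternion algebra for each $x \in X$. For a line $\ell = \{x, y, z\} \subset X$, Albert's common slot theorem lets us write
\[
\beta(x) = (f, g), \qquad \beta(y) = (f, h), \qquad \beta(z) = (f, gh)
\]
with $f, g, h \in K^\times$. As $-1$ is a square, the sum of the three norm forms is Witt equivalent to the Pfister form $\langle\!\langle f, g, h \rangle\!\rangle$. So $[q_\ell] = (f, g, h)$ by Example \ref{arason}.

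Fix a discrete valuation $v$ of $K$, trivial on $\C$, with residue field $\kappa$ and residue map $\partial$. Put $a := \partial \circ \beta \colon V \to H^1(\kappa, \Z/2)$ and $U := \ker a$. Specialization gives a linear map $\bar\beta \colon U \to H^2(\kappa, \Z/2)$. We claim that
\begin{equation} \label{residue}
\partial [q_\ell] = a(x) \cup a(y) + \sum_{u \in \ell \cap U} \bar\beta(u).
\end{equation}
Cup squares of degree one classes vanish, so both sides are symmetric in $x, y, z$. We may pass to the completion of $K$.

Suppose that $v(f)$ is odd. Multiplying $g$ and $h$ by powers of $f$ and by squares, we make them units. Then $a(x) = (\bar g)$, $a(y) = (\bar h)$, and $\partial[q_\ell] = (\bar g, \bar h)$. For $u \in \ell \cap U$, the second slot of $\beta(u)$ is a square, so $\bar\beta(u) = 0$. This gives \eqref{residue}.

Otherwise we may assume that $f$ is a unit, and not a square, for else all terms vanish. Then $a(x)$ and $a(y)$ are multiples of $(\bar f)$, so their product is zero. A point of $\ell$ is in $U$ exactly when its second slot has even valuation. If all three are in $U$, both sides of \eqref{residue} are zero. If not, exactly one is, say $x$. We make $g$ a unit, and both sides equal $(\bar f, \bar g)$. The claim is proved.
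\end{para}

\begin{proof}[Proof of Theorem \ref{B}\eqref{B2}]
Suppose that $\partial\epsilon \ne 0$. The three lines of $\Pi$ through $o$ can be written as $\{o, y_j, o + y_j\}$ with $y_1 + y_2 + y_3 = 0$. Add \eqref{residue} over these lines. The cup products cancel and $o$ is counted three times, so \eqref{values} gives
\[
\partial\epsilon = \bar\beta\Bigl( \sum_{u \in \Pi \cap U} u \Bigr).
\]
The nonzero vectors of an $\F_2$-vector space have sum zero unless its dimension is $1$. So $\Pi \cap U$ is a single point $u$, and $\bar\beta(u) \ne 0$. By \eqref{residue}, each line $\ell \subset \Pi$ through $u$ has $\partial[q_\ell] = \bar\beta(u) \ne 0$, and so contains $o$ by \eqref{values}. This forces $u = o$.

The same argument gives $\Pi' \cap U = \{o'\}$. But $o$ lies in $\Pi'$ and in $U$, and $o \ne o'$, a contradiction. Therefore $\epsilon$ is unramified, and $H^3_\nr(Y) = \Z/2$.

Finally, $Q$ and $D$ take products of groups to direct sums, the latter by \eqref{product}. So $\cA(Y^k) = \cA(Y)^k$ by Proposition \ref{ident}. Pullback along the projections $Y^k \to Y$, and along the inclusions of the factors, preserves unramified classes. Hence $H^3_\nr(G^k/H^k) = (\Z/2)^k$.
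\end{proof}

\end{document}
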